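\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newcommand\F{\mathcal F}
\newcommand\eps{\varepsilon}

\begin{document}
\title{A subquadratic bound for anti-chains of linearly separable sets and for monotone paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an anti-chain of subsets cut off by half-planes from $n$ points in the plane has at most $n^2/2^{(\log n)^\gamma}$ members, for an absolute constant $\gamma>0$. This follows from the same bound for the length of a monotone path in an arrangement of $n$ lines. The previous upper bounds were quadratic, and known constructions show that $\gamma$ cannot exceed $1/2$. We also settle the path problem for pseudo-lines, where the answer is $\Theta(n^2)$.
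\end{abstract}

\section{Introduction}

Consider a set $P$ of $n$ points in general position in the plane. The subsets of $P$ that can be cut off by a half-plane are called \emph{linearly separable}, and we order them by inclusion. Those of a fixed size $k$, the $k$-sets, form an anti-chain. Dey~\cite{D98} bounded their number by $O(n^{4/3})$, and a recent preprint~\cite{O26} lowers this exponent. Other anti-chains can be far larger. Pinchasi and Rote~\cite{PR07} studied the following question, which they attribute to Morris and to Efrat.

\begin{problem}
Determine $g(n)$, the largest size of an anti-chain of linearly separable subsets of an $n$-point set.
\end{problem}

They tied it to an older question. A \emph{monotone path} in an arrangement of lines is the graph of a continuous function that is contained in the union of the lines. Its \emph{length} is the number of its maximal segments, one more than the number of its turns.

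\begin{problem}\label{problem-path}
Determine $\lambda(n)$, the largest length of a monotone path in an arrangement of $n$ lines.
\end{problem}

It is shown in \cite[Section 2]{PR07} that
\begin{equation}\label{eq:PR}
\lambda(n)/2\le g(n)\le 2\lambda(n)+4 .
\end{equation}
Sharir (see~\cite{E87}), Matou\v sek~\cite{M91}, and Radoi\v ci\'c and T\'oth~\cite{RT03} constructed paths of length $\Omega(n^{3/2})$, $\Omega(n^{5/3})$ and $\Omega(n^{7/4})$, respectively. The record is $n^2/2^{O(\sqrt{\log n})}$, due to Balogh, Regev, Smyth, Steiger and Szegedy~\cite{BRSSS04}, and by \eqref{eq:PR} it carries over to $g(n)$. In the other direction, Dumitrescu~\cite{D05} proved subquadratic bounds for lines with a bounded number of slopes. For general arrangements we know of no earlier bound $o(n^2)$. We prove one in Sections~\ref{section:clusters}--\ref{section:main}.

\begin{theorem}\label{theorem:lines}
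There is an absolute constant $\gamma>0$ such that, for all large $n$, both $g(n)$ and $\lambda(n)$ are at most $n^2/2^{(\log n)^\gamma}$.
\end{theorem}

Thus both functions have the form $n^2/2^{(\log n)^{\Theta(1)}}$. We do not determine the exponent. Our $\gamma$ is very small, we do not improve the construction of~\cite{BRSSS04}, and it remains open whether its exponent $1/2$ is the truth.

The upper bound $4\binom n2+1$ on $g(n)$ in~\cite{PR07} holds more generally for convex pseudo-discs, where it is tight up to a constant factor. Problem~\ref{problem-path} has a topological version too. An \emph{arrangement of pseudo-lines} is a family of graphs of continuous functions, any two of which meet exactly once and cross there. Matou\v sek~\cite{M91} found such arrangements with monotone paths of length $\Omega(n^2/\log n)$. In Section~\ref{section:pseudo} we remove the logarithm, which shows that Theorem~\ref{theorem:lines} depends on the lines being straight.

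\begin{theorem}\label{theorem:pseudo}
The largest length of a monotone path in an arrangement of $n$ pseudo-lines is $\Theta(n^2)$.
\end{theorem}

The proof of Theorem~\ref{theorem:lines} has three steps. A very long path forces many places where three lines with fixed, well separated directions nearly meet. At each such place we record, on a logarithmic scale, how the number of nearby lines grows with the distance (Section~\ref{section:clusters}). This \emph{profile} consists of a few ranges of slope almost $1$ and is almost flat between them (Section~\ref{section:runs}). Finally, the path needs crossing pairs of nearly vertical lines to get through such a range. These lines must be shared by many places, which is incompatible with the shape of the profile (Section~\ref{section:main}).

Some ingredients have precedents. Lemma~\ref{lemma:real}(a) is the Hardy--Littlewood maximal inequality, Lemma~\ref{lemma:few} is a variant of the bound for few slopes in~\cite{D05}, and Lemma~\ref{lemma:balance} uses the Hellinger sums of Kakutani~\cite{K48}. The division of scales into uniform and atomic ones follows the spirit of Hochman's inverse theorem~\cite{H14}. Rigidity of three families of lines also plays a role, in a different form, in~\cite{O26}. Apart from \eqref{eq:PR}, we prove everything we use.

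\section{Clusters of lines and their profiles}\label{section:clusters}

Logarithms are to base $2$. Put
\[
N=\log n,\qquad \kappa=\lceil N^\gamma\rceil,\qquad K=2^\kappa .
\]
Until the end of Section~\ref{section:main} we assume that $n$ is large and that an arrangement of $n$ lines has a monotone path $\Gamma$ with at least $n^2/K$ turns. We shall reach a contradiction for a suitably small $\gamma$. By \eqref{eq:PR}, this proves Theorem~\ref{theorem:lines} with any smaller exponent. After a small perturbation, no line is vertical, no two are parallel, no three are concurrent, and the vertices have distinct abscissae.

We write $X\lessapprox Y$ for $X\le K^{O(1)}Y$. \emph{Implicit constants never depend on $\gamma$}; only the lower bound on $n$ does. Note that $K=n^{o(1)}$ and that $K$ exceeds every fixed power of $N$. The word \emph{most} means at least $99$ percent.

We begin with three facts about finite sets of numbers.

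\begin{lemma}\label{lemma:real}
Let $Y,Z$ be sets of at most $n^2$ real numbers, and let $\Lambda\ge4$.
\begin{enumerate}
\item[(a)] For all but $2|Z|/\Lambda$ points $y\in Y$, every interval $J\ni y$ satisfies $|Z\cap J|\le\Lambda|Y\cap J|$.
\item[(b)] Let $\nu_y(\rho)=\min(|Y\cap[y-\rho,y]|,|Y\cap[y,y+\rho]|)$. For all but $O(N^2|Y|/\Lambda)$ points $y\in Y$, we have $\nu_y(\rho')\le\Lambda(\rho'/\rho)\nu_y(\rho)$ whenever $0<\rho\le\rho'$.
\item[(c)] For all but $O(N^3|Y|/\Lambda)$ points $y\in Y$, we have
\[
\frac{|Z\cap J|}{|Y\cap J|}\le\Lambda\frac{|Z\cap J'|}{|Y\cap J'|}
\]
whenever $J\subseteq J'$ are closed intervals that both start at $y$ or both end at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), cover the exceptional points by intervals with $|Y\cap J|<|Z\cap J|/\Lambda$. A minimal such cover covers no number more than twice.

For (b) and (c), write $Y=\{y_1<y_2<\cdots\}$. By symmetry we count only the exceptional points $y_i$ for which $\nu_{y_i}(\rho)$ is attained on the right, or for which $J,J'$ start at $y_i$. Let $\mu,\mu'$ be the numbers $\nu_{y_i}(\rho),\nu_{y_i}(\rho')$ in (b), and $|Y\cap J|,|Y\cap J'|$ in (c). Choose powers of two $m\in[\mu,2\mu)$ and $m'\in(\mu'/2,\mu']$. Then $m'/m>\Lambda/4$.

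There are $O(N^2)$ pairs $(m,m')$, and we fix one. Cut $Y$ into at most $2|Y|/m'$ blocks of $m'$ consecutive points, the last block possibly shorter. We count the exceptional points in one block. Ignoring its last $m<4m'/\Lambda$ points, we may assume that $y_{i+m}$ is in the block of $y_i$.

In (b), the block has diameter $d\le2\rho'$, and $y_{i+m}-y_i>\rho>\Lambda md/(8m')$. These differences add up to at most $md$, so there are at most $8m'/\Lambda$ such points.

In (c), let $z_i$ count the points of $Z$ in the closed interval from $y_i$ to the end of the block. Then $|Z\cap J|\le z_i-z_{i+m}$ and $|Z\cap J'|\ge z_i$, so $(z_i-z_{i+m})/z_i>\Lambda m/(4m')$. Along a residue class of $i$ modulo $m$, these ratios add up to at most $1+\frac12+\dots+\frac1{n^2}=O(N)$. Hence there are $O(Nm'/\Lambda)$ such points.
\end{proof}

A \emph{slab} is a vertical strip with no vertex on its boundary. A line is \emph{used} in a slab if it contains a piece of $\Gamma$ there. For used lines, write $\ell\prec\ell'$ if $\ell'$ is below $\ell$ on the left side of the slab and above it on the right side. This is a partial order, and its chains are the sets of used lines that cross pairwise in the slab.

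If $\ell$ is maximal, then the difference $\ell-\Gamma$ is nondecreasing near each of its zeros in the slab. Therefore:
\begin{itemize}
\item[$(*)$] Within the slab, a maximal line meets $\Gamma$ in a single segment, is below $\Gamma$ before that segment, and is above $\Gamma$ after it. The reverse holds for minimal lines. If $\Gamma$ turns in the slab, then no line is both maximal and minimal, and every maximal line crosses every minimal line.
\end{itemize}

\begin{lemma}\label{lemma:few}
If a slab contains at most $r$ vertices and its chains have at most $q$ lines, then $\Gamma$ has $O_q((r+1)^{1-2^{1-q}})$ segments in it.
\end{lemma}

\begin{proof}
We use induction on $q$. There is nothing to prove if $\Gamma$ does not turn, and this covers $q=1$. Otherwise, by $(*)$, either the maximal lines or the minimal lines number at most $\sqrt r$. Remove their segments from $\Gamma$. At most $\sqrt r+1$ pieces remain. After trimming their ends, they span disjoint slabs whose chains have at most $q-1$ lines. With $\theta=2^{2-q}$, induction and concavity bound the number of segments by
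\[
\sqrt r+O_q\bigl((\sqrt r+1)^\theta(r+\sqrt r+1)^{1-\theta}\bigr)=O_q\bigl((r+1)^{1-\theta/2}\bigr).\qedhere
\]
\end{proof}

\begin{definition}
Fix a bounded number of disjoint families of lines of the arrangement, and a number $r\lessapprox1$. A \emph{cluster} consists of a slab with at most $r$ vertices and one line from each family, where these lines are used in the slab and cross pairwise in it. A \emph{system} is a set of $\gtrapprox n^2$ clusters with non-overlapping slabs.
\end{definition}

Two clusters of a system share at most one line, since two lines cross only once.

\begin{lemma}\label{lemma:dense}
Most clusters of a system have the following property. Let $\ell$ be a line of the cluster, and let $J\subset\ell$ be a segment that meets its slab. Let $w$ count the clusters that contain $\ell$ and whose slab is crossed completely by $J$. Then $J$ contains $\lessapprox1+w$ vertices.
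\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemma:real}(a) on every line $\ell$, with $\Lambda=K^{O(1)}$. Take for $Z$ the vertices on $\ell$, and for $Y$ the midpoints of the pieces of $\ell$ in the slabs of its clusters. At most $2n^2/\Lambda$ clusters are exceptional. For any other cluster, extend $J$ across its slab. The extended segment contains at most $w+3$ points of $Y$.
\end{proof}

Every family other than that of $\ell$ has at least $w$ lines crossing $J$. So, up to adding $1$ and up to factors $K^{O(1)}$, each of these families crosses $J$ as often as all the lines together do.

\begin{lemma}\label{lemma:tame}
Fix a constant $0<\eta<1/100$. After an affine map that preserves the vertical direction, there is a system with three families $A,B,C$ whose slopes lie in $(0,\eta]$, $[1,1+\eta]$ and $[1/\eta,\infty)$, respectively.
\end{lemma}

\begin{proof}
Let $q$ be a large constant. By Lemma~\ref{lemma:few}, there is an $r\lessapprox1$ such that every slab with at most $r$ vertices and at least $r/(2K)$ turns has a chain of $q$ lines. Distribute the vertices among at most $n^2/r$ non-overlapping slabs with at most $r$ vertices each. At least $n^2/(2Kr)$ of them have such a chain. Split the lines into $\lceil4Kr\rceil$ classes of consecutive slopes and almost equal sizes. At most $n^2/(8Kr)$ pairs lie in a common class. Discard the slabs where such a pair crosses.

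Among any $q$ numbers there are, possibly after a change of sign, eleven numbers $s_1<\dots<s_{11}$ with $s_i-s_1\le\eta(s_{i+1}-s_1)$ for all $i$. To see this, divide the range of the numbers into $\lceil3/\eta\rceil$ equal parts and keep the most populous part. Set aside the extreme number farther from that part. Its distance from the part is at least $1/\eta$ times the length of the part. After $19$ rounds, ten of the numbers set aside lie on the same side of the last part, and any number in that part serves as $s_1$.

Apply this to the slopes in each chain. In $\gtrapprox n^2$ slabs we obtain the same sign and the same eleven classes. Fix one of these slabs, and reflect and shear the plane so that its slopes are $0=s_1<\dots<s_{11}$, with $s_i\le\eta s_{i+1}$. The slopes of the $i$-th class lie between $s_{i-1}$ and $s_{i+1}$, where $s_{12}=\infty$. Let $A,B,C,C'$ be the classes with $i=2,5,8,11$. We now have a system with four families of positive slopes, where each slope in one family is at most $\eta$ times each slope in the next. It remains to make the slopes in $B$ nearly equal.

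There are $\gtrapprox n$ lines $b\in B$ that each belong to $\gtrapprox n$ clusters satisfying Lemma~\ref{lemma:dense}. Call them \emph{rich}. For a rich $b$, let $v$ and $v'$ be its crossings with the $C$-lines of the first and the last such cluster. Let $\rho$ be the horizontal width of $vv'$, and let $J$ and $J'$ be the initial and final pieces of $vv'$ of width $\eta\rho$.

The segment $vv'$ is crossed by $\gtrapprox n$ lines of $A$. They meet the $C$-line through $v$ in the piece of width $\eta\rho$ that starts at $v$. By Lemma~\ref{lemma:dense}, this piece is crossed by $\gtrapprox n$ lines of $C'$, and these lines cross $J$. By Lemma~\ref{lemma:dense} on $b$, each of $A$ and $C$ has $\gtrapprox n$ lines crossing $J$. The same holds for $J'$.

By averaging, there are $a\in A$ and $c\in C$ such that, for $\gtrapprox n$ rich lines $b$, the line $a$ crosses $J$ and the line $c$ crosses $J'$. Put the origin at $a\cap c$. For such a line $b$, of slope $s$, let $-\xi$ be the abscissa of $a\cap b$ and $\upsilon$ the ordinate of $b\cap c$. The separation of the slopes gives
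\[
(1-3\eta)\rho\le\xi\le\rho,\qquad (1-3\eta)s\rho\le\upsilon\le s\rho .
\]
The lines of $C$ that cross $J$ meet $a$ at abscissae within $\eta\rho$ of $-\xi$. So $a$ has $\gtrapprox n$ vertices over $[-2\xi,-\xi/2]$. As $a$ has fewer than $n$ vertices, $\lfloor\log\xi\rfloor$ takes $\lessapprox1$ values as $b$ varies. Likewise, the lines of $A$ that cross $J'$ meet $c$ at ordinates within $\eta s\rho$ of $\upsilon$, so $\lfloor\log\upsilon\rfloor$ takes $\lessapprox1$ values.

Since $s$ is within a factor $2$ of $\upsilon/\xi$, there are $\gtrapprox n$ rich lines whose slopes agree up to a factor $1+\eta$. Keep only these lines in $B$, drop $C'$, and rescale the $y$-axis.
\end{proof}

From now on we work with this system. The absolute constant $\eta$ is chosen in Section~\ref{section:runs}. The lines of a cluster are denoted by $a,b,c$.

\begin{definition}
In each cluster choose a turn $z$ of $\Gamma$ that lies on $a$ and in the slab. We call $z$ the \emph{anchor}. Count the vertices on $a$ within distance $2^t$ to the right of $z$, and those within distance $2^t$ to the left, including $z$ both times. Let $U^+(t)$ and $U^-(t)$ be the logarithms of these numbers. The \emph{profile} of the cluster is $U=\min(U^+,U^-)$.
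\end{definition}

\begin{lemma}\label{lemma:profile}
Most clusters have the following properties.
\begin{enumerate}
\item[(i)] $U(t')-U(t)\le t'-t+O(\kappa)$ for all $t\le t'$.
\item[(ii)] For $X\in\{A,B,C\}$, let $2^{f_X^+(t)}-1$ and $2^{f_X^-(t)}-1$ be the numbers of lines of $X$ that pass above $z$ and below $z$, respectively, within distance $2^t$. The six functions $f_X^\pm$ and the two functions $U^\pm$ all equal $U+O(\kappa)$. In particular, $U(\infty)=N-O(\kappa)$.
\item[(iii)] If at most $T\ge1$ lines separate $z$ from a point $u$, then $U(\log|zu|)\le\log T+O(\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Lemma~\ref{lemma:real}(b), applied to the vertices on each line with $\Lambda=K^{O(1)}$.

For (ii), let $\delta$ be the larger of the distances from $z$ to $a\cap b$ and to $a\cap c$. Both points lie in the slab, so $U(\log\delta)\le\log r=O(\kappa)$. Write $f\sim g$ if $f(t)\le g(t+O(1))+O(\kappa)$ for all $t\ge\log\delta$, and vice versa.

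The angles between different families are bounded below. Hence a line at distance $d$ from a point of a line $\ell$ of another family crosses $\ell$ at distance $\Theta(d)$ from that point. Moving the center from $z$ to $a\cap b$ or to $a\cap c$ changes distances by at most $\delta$, and changes the side of at most $r+2$ lines. Apply Lemma~\ref{lemma:dense} to the two rays of $a$ from $z$, the two rays of $b$ from $a\cap b$, and the right ray of $c$ from $a\cap c$. This gives, in turn,
\[
U^+\sim f_B^-\sim f_C^-,\quad U^-\sim f_B^+\sim f_C^+,\quad f_A^+\sim f_C^-,\quad f_A^-\sim f_C^+,\quad f_A^+\sim f_B^+ .
\]
So all eight functions are related to one another, and hence to $U$. By (i) the shifts in $t$ can be dropped, which proves (ii) for $t\ge\log\delta+O(1)$. For smaller $t$ all the functions are $O(\kappa)$, by monotonicity.

For (iii), the segment $zu$ makes an angle bounded below with all lines of $A$ or with all lines of $C$. It is crossed by every line of that family that passes on the appropriate side of $z$ within distance $\Omega(|zu|)$. Now use (i) and (ii).
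\end{proof}

\section{The shape of a profile}\label{section:runs}

A \emph{dyadic interval} is a set $2^j[i,i+1)$ or $2^j([i,i+1)+(-1)^j/3)$, with $i,j\in\mathbb Z$. Each of these two grids is nested. For every $x$ and $j$, some dyadic interval of length $2^j$ contains $x$ at distance at least $2^j/6$ from both of its ends.

Fix a constant $\eps=2^{-e}$, with $e$ a positive integer. Let $I$ be an interval that meets two finite sets $Y$ and $Z$, and cut it into $1/\eps$ equal parts. Call $I$ \emph{balanced} if the distributions of $Y\cap I$ and of $Z\cap I$ among the parts differ by at most $\eps$ in the $\ell_1$-norm, and \emph{unbalanced} otherwise. If $I$ is balanced, then every interval $J\subseteq I$ satisfies
\begin{equation}\label{eq:balance}
\frac{|Y\cap J|}{|Y\cap I|}\le\frac{|Z\cap J^+|}{|Z\cap I|}+\eps,
\end{equation}
where $J^+$ is $J$ extended by $\eps|I|$ at both ends. The same holds with $Y$ and $Z$ exchanged.

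\begin{lemma}\label{lemma:balance}
Let $|Y|,|Z|\le n$ and $\Lambda\ge2$. All but $n/\Lambda$ points of $Y$ lie in only $O(\log\Lambda)$ unbalanced dyadic intervals $I$ with $|Y\cap I|\le\Lambda|Z\cap I|$.
\end{lemma}

\begin{proof}
Consider one grid, and only the lengths $2^j$ with $j$ in one residue class modulo $e$. The children of an interval are then its $1/\eps$ parts. Only finitely many intervals are unbalanced. Put $\Phi(I)=\sqrt{|Y\cap I|\,|Z\cap I|}$. For two probability vectors, the Cauchy--Schwarz inequality gives
\[
\Bigl(\sum|p_i-q_i|\Bigr)^2\le4-4\Bigl(\sum\sqrt{p_iq_i}\Bigr)^2 .
\]
So the sum of $\Phi$ over the children of $I$ is at most $\Phi(I)$, and it is at most $(1-\eps^2/8)\Phi(I)$ if $I$ is unbalanced. Consequently, disjoint intervals with at least $m$ unbalanced proper ancestors each satisfy $\sum\Phi(I)\le(1-\eps^2/8)^mn$.

If a point lies in more than $m$ intervals of the kind in the statement, then the smallest of them has $m$ such ancestors and satisfies $|Y\cap I|\le\sqrt\Lambda\,\Phi(I)$. Passing to the maximal ones among these intervals, we see that there are at most $\sqrt\Lambda(1-\eps^2/8)^mn$ such points. Take a suitable $m=O(\log\Lambda)$ and sum over the $2e$ choices of grid and residue class.
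\end{proof}

\begin{lemma}\label{lemma:runs}
Let $\eta$ be a suitable absolute constant. After deleting at most half of the clusters, we obtain a system in which at least half of the clusters satisfy Lemmas~\ref{lemma:dense} and~\ref{lemma:profile} and have the following property. There is a union $R$ of $O(\kappa)$ intervals with integer endpoints, called \emph{runs}, such that for all $s\le t$,
\begin{equation}\label{eq:runs}
0.9\,|R\cap[s,t]|-O(\kappa^2)\le U(t)-U(s)\le|R\cap[s,t]|+O(\kappa^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $k$ be a large constant, and put $\eta=\eps=2^{-3k}$ and $m=k+6$. We identify points on a line with their abscissae. For a cluster, let $x$ be the abscissa of $a\cap b$. For an integer $j$, put $\rho=2^{j+1}$ and $L=2^k\rho$.

Compare the crossings of $b$ with $A$ and its crossings with $C$. Call $j$ \emph{bad} for the cluster if some dyadic interval of length $8L$ that contains $x$ is unbalanced for these two sets. By Lemma~\ref{lemma:dense}, the hypothesis on $I$ in Lemma~\ref{lemma:balance} holds with $\Lambda=K^{O(1)}$ for most clusters. So most clusters have only $O(\kappa)$ bad integers. Delete the others.

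For the remaining system, let $Y$ be the set of the numbers $x$ of all clusters that contain $a$, and put
\[
G(j)=\log|Y\cap[x-2^j,x+2^j]| .
\]
For most clusters $G(j)=U(j)+O(\kappa)$. This follows from Lemmas~\ref{lemma:dense} and~\ref{lemma:profile}, because $a\cap b$ is within distance $\delta$ of $z$ and $U(\log\delta)=O(\kappa)$.

Next compare $Y$ with the crossings of $a$ with $C$. Call $j$ \emph{regular} if it is not bad and no dyadic interval of length $64L$ that contains $x$ is unbalanced for these two sets. For most clusters, all but $O(\kappa)$ integers are regular, again by Lemma~\ref{lemma:balance}. Finally, call $j$ \emph{growing} if $G(j+1+m)-G(j+1)\ge0.95m$.

\begin{claim}\label{claim:grow}
Suppose that $G(j)\ge2$ and that $j$ is regular. Suppose also that another cluster, with lines $a,b',c'$, has $\rho/2<|x'-x|\le\rho$, and that $j$ is not bad for it. Then $j$ is growing.
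\end{claim}

\begin{proof}
Here the implicit constants are independent of $k$. Write $X_\ell(J)$ for the number of lines of the family $X$ that cross $\ell$ over $J$, and put $\Delta=x'-x$. Within $O(L)$ of $x$, a line of $C$ crosses $a$, $b$ and $b'$ at the same abscissa, up to $O(\eps L)$. A line of $A$ that crosses $b$ at $\xi$ crosses $b'$ at $\xi+\Delta+O(\eps L)$.

Choose dyadic intervals $I\supset[x-10L,x+10L]$ of length $64L$, and $I_b\supset[x-L,x+L]$ and $I_{b'}\supset[x'-L,x'+L]$ of length $8L$. Since $G(j)\ge2$, some line of $C$ crosses $a$ within $\rho/2$ of $x$. Hence all three intervals meet both of the relevant sets, on $a$, $b$ and $b'$ respectively, and they are balanced. Put
\[
W=C_a(I),\qquad \mu=\frac{C_b(I_b)}{A_b(I_b)},\qquad \mu'=\frac{C_{b'}(I_{b'})}{A_{b'}(I_{b'})} .
\]
Both numerators are at most $W$. Suppose that $\mu\le\mu'$. For every interval $J\subseteq[x-L/2,x+L/2]$, two applications of \eqref{eq:balance} give
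\begin{align*}
C_a(J)\le C_b(J_1)&\le\mu A_b(J_2)+\eps W\le\mu'A_{b'}(J_3+\Delta)+\eps W\\
&\le C_{b'}(J_4+\Delta)+2\eps W\le C_a(J_5+\Delta)+2\eps W,
\end{align*}
where each $J_i$ is $J$ extended by $O(\eps L)$ at both ends. If $\mu>\mu'$, exchange $b$ and $b'$ to get the same conclusion with $-\Delta$.

Apply this $2^{k-2}$ times, starting from $J_0=[x-2\rho,x+2\rho]$. We obtain $2^{k-2}$ subintervals of $I$, of length at most $5\rho$, whose midpoints are $|\Delta|>\rho/2$ apart. Each is crossed on $a$ by at least $C_a(J_0)-2^{-k}W$ lines of $C$, and no point lies in more than $11$ of them. Hence $C_a(J_0)=O(2^{-k})W$. As $I$ is balanced, it follows that $|Y\cap[x-\rho,x+\rho]|=O(2^{-k})|Y\cap I|$. So $G(j+1+m)-G(j+1)\ge k-O(1)$, which suffices for large $k$.
\end{proof}

Count the clusters containing $a$ for which $j$ is bad and $|x'-x|\le2^{j+1}$, and let $w_j$ be this number divided by $2^{G(j+2)}$. A cluster for which $j$ is bad contributes at most $1$ to the sum of $w_j$ over all clusters. Indeed, if it is counted by $p$ clusters, then each of them has $2^{G(j+2)}\ge p$. So $\sum_jw_j=O(\kappa)$ on average, and therefore for most clusters.

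Fix a cluster with all the properties above. Let $j_0$ be the least integer with $G(j_0)\ge2$. Then $G(j_0)=O(\kappa)$ by Lemma~\ref{lemma:profile}(i), and we consider only $j\ge j_0$. Put $e_j=G(j+1)-G(j)$. Call $j$ \emph{active} if $e_j\ge0.05$, and \emph{ordinary} if it is regular and $2^mw_j\le0.01$. Only $O(\kappa)$ integers are not ordinary. We make two observations.

If $j$ is ordinary and not growing, then Claim~\ref{claim:grow} gives
\[
1-2^{-e_j}\le2^{G(j+2)-G(j+1)}w_j\le2^mw_j .
\]
So $j$ is not active, and $e_j=O(w_j)$.

If $j$ is growing, then $(j,j+m]$ contains an active integer. The last one, $j'$, satisfies $G(j'+1)-G(j+1)\ge0.9m\ge0.9(j'-j)$.

Start at the first active integer, and jump from $j$ to $j'$ until an integer that is not ordinary is reached. This must happen, as $G$ is bounded. The interval from the starting integer to the final integer plus one is a run. Repeat from the next active integer. There are $O(\kappa)$ runs, and $G(t)-G(s)\ge0.9(t-s)-O(1)$ for integers $s\le t$ in one run.

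The steps $[j,j+1]$ outside the runs are not active. Those that are ordinary and not growing increase $G$ by $O(\sum w_j)=O(\kappa)$ in total. The others number $O(\kappa)$, because a growing one lies at most $m$ steps before the start of a run. So $G$ increases by $O(\kappa)$ outside the runs. Now \eqref{eq:runs} follows from $G=U+O(\kappa)$ and from Lemma~\ref{lemma:profile}(i), applied once to each run.
\end{proof}

\section{Proof of Theorem \ref{theorem:lines}}\label{section:main}

Let $\beta\ge400$ be an integer, to be chosen at the very end, and put $\gamma=1/(\beta+7)$. Implicit constants do not depend on $\beta$. Since $U$ increases from $0$ to $N-O(\kappa)$, the runs have total length at least $N/2$.

We first choose in each profile a range of growth that has little growth below it, compared with the oscillation of the whole profile.

\begin{lemma}\label{lemma:choice}
For every profile as in Lemma~\ref{lemma:runs} there are integers $M$, $t_0$ and $t_1=t_0+\tau$ with
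\[
\kappa^4\le M\le N/\kappa^2,\quad \tau=\Omega(\kappa^3),\quad U(t_0)\le M,\quad U(t_1)-U(t_0)\ge0.8\tau,
\]
such that the following holds. Let $\tau/20\le\sigma\le N/\kappa^{3/2}$, and put $\phi(t)=U(t+\sigma)-U(t)$. Then there are $O(\kappa)$ numbers $s_1<s_1'<s_2<s_2'<\cdots$, consecutive ones at least $\sigma$ apart, with
\begin{equation}\label{eq:large}
\sum_i\bigl(\phi(s_i)-\phi(s_i')\bigr)\ge\beta M/50 .
\end{equation}
\end{lemma}

\begin{proof}
A \emph{cover} is a union $\mathcal I$ of $D\ge1$ disjoint intervals with integer endpoints. Its \emph{cost} is
\[
E=\kappa^4+|R\setminus\mathcal I|+10\,|\mathcal I\setminus R| .
\]
Choose a cover that minimizes $ED^\beta$. Comparison with the cover $R$ shows that $D=O(\kappa)$ and $E\le\kappa^4O(\kappa)^\beta$. So $M=2E$ is at most $N/\kappa^2$ for large $n$.

Let $I=[t_0,t_1]$ be the first interval of the cover. By \eqref{eq:runs}, $U(t_0)\le M$. We claim that
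\[
|I\cap R|-10\,|I\setminus R|\ge\beta E/D .
\]
If $D\ge2$, the left side is the increase in cost when $I$ is removed, and the claim follows from minimality. If $D=1$, the left side is at least $N/2-E$. Thus $\tau\ge\beta E/D=\Omega(\kappa^3)$ and $|I\cap R|\ge\frac{10}{11}\tau$, and \eqref{eq:runs} gives $U(t_1)-U(t_0)\ge0.8\tau$.

Given $\sigma$, merge the intervals of the cover into blocks by filling all spaces shorter than $\sigma$. Keep only the blocks that contain an original interval of length at least $\sigma$, and let $D'$ be their number. The longest original interval has length $\Omega(N/\kappa)$, so $D'\ge1$. The kept blocks form a cover of cost at most $E+10\sigma(D-D')$. By minimality,
\[
10\sigma(D-D')\ge E\bigl((D/D')^\beta-1\bigr)\ge\beta E(D-D')/D' .
\]
So $\sigma D'\ge\beta E/10$ if $D'<D$. If $D'=D$, then $\sigma D'\ge\tau D/20\ge\beta E/20$.

In the $i$-th kept block choose $[s_i,s_i+\sigma]$ inside an original interval, and let $s_i'$ be the right end of the block. The intervals $(s_i',s_i'+\sigma)$ avoid $\mathcal I$. By \eqref{eq:runs}, the sum in \eqref{eq:large} is at least
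\[
0.9(\sigma D'-E/10)-E-O(\kappa^3)\ge0.045\beta E-2E\ge\beta M/50.\qedhere
\]
\end{proof}

There are $O(N^2)$ possible pairs $(M,\tau)$. So we can fix a set $\F$ of $\gtrapprox n^2$ clusters as in Lemma~\ref{lemma:runs} that share $M$ and $\tau$. The numbers $t_0,t_1$ still depend on the cluster. Put $S=2^{\tau/10}$, and call a line \emph{steep} if its slope has absolute value at least $S$.

\begin{lemma}\label{lemma:steep}
To $n^22^{-O(M)}$ clusters of $\F$ one can assign non-overlapping slabs with the following properties. The slab assigned to a cluster contains its anchor and $2^{O(M)}$ vertices, and two steep lines that are used in this slab cross in it.
\end{lemma}

\begin{proof}
Suppose that no two used steep lines cross in some slab where $\Gamma$ turns. Then those of positive slope are maximal and those of negative slope are minimal. By $(*)$, their slopes all have the same sign.

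For a cluster with anchor $z$, count the vertices of the whole arrangement in the two closed vertical strips of width $2^t$ on either side of $z$. Let $\Theta(t)$ be the logarithm of the smaller count. Apply Lemma~\ref{lemma:real}(a) and (b) to abscissae. For most clusters of $\F$, every vertical strip that contains $z$ and $T$ vertices contains $\gtrapprox T$ anchors of $\F$, and
\[
\Theta(t')-\Theta(t)\le t'-t+O(\kappa)\qquad(t\le t').
\]
We consider only these clusters.

The lines of $A$ that pass above $z$ cross the lines of $C$ that pass below $z$ to the right of $z$, and symmetrically on the left. So Lemma~\ref{lemma:profile} gives $\Theta(t_1)\ge2U(t_1)-O(\kappa)$, and therefore
\begin{equation}\label{eq:theta}
\Theta(t)\ge2U(t_0)+0.6\tau+(t-t_0)-O(\kappa)\qquad(t\le t_1).
\end{equation}
A cluster is determined by its lines from $A$ and $B$. Hence Lemma~\ref{lemma:profile} also gives:
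\begin{itemize}
\item[$(\dagger)$] At most $2^{2U(t)+O(\kappa)}$ clusters have the crossing of these two lines within distance $O(2^t)$ of $z$.
\end{itemize}

\noindent{\bf Case 1.} At least half of the clusters have $\Theta(t_0-\tau/5)\ge10M$.

Put $T=2^{8M}$. Distribute the vertices among $O(n^2/T)$ non-overlapping wide slabs with at most $T$ vertices each, without cutting the slab of any cluster. Then $\gtrapprox n^2/T$ wide slabs each contain $\gtrapprox T$ clusters of this case. It suffices to find two used steep lines that cross in each such wide slab.

Let $W$ be its width. For each of these clusters we have $W\le2\cdot2^{t_0-\tau/5}$, so $2SW\le2^{t_0}$. By $(\dagger)$, at most $2^{2M+O(\kappa)}$ anchors in the wide slab are within height $2SW$ of the anchor of that cluster. We can therefore select $p\ge2^{5M}$ anchors $z_1,\dots,z_p$, from left to right, whose heights $y_1,\dots,y_p$ differ pairwise by more than $2SW$. Their lines $a_1,\dots,a_p$ are distinct.

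Suppose that no two used steep lines cross. By symmetry, assume that they all have positive slope. (Of the lines $a_j$ we use only that their slopes lie in $[-1,1]$.) Then $\Gamma$ never descends by more than $SW$ within the wide slab. So $y_{i+1}>y_i+2SW$, and between $z_i$ and $z_{i+1}$ the path has a segment on a steep line $h_i$. These lines are distinct by $(*)$, since the anchors are turns.

Let $j\ge i+2$. Along its segment, $h_i$ has height at most $y_{i+1}+SW<y_j-SW$, so it is below $a_j$. At the abscissa of $z_j$ it is above $\Gamma$ by $(*)$, and hence above $a_j$. We have found $\binom{p-1}2>T$ vertices in the wide slab, a contradiction.

\medskip
\noindent{\bf Case 2.} At least half of the clusters have $\Theta(t_0-\tau/5)<10M$.

Consider one of them. By \eqref{eq:theta} we have $\tau=O(M)$, and hence $\Theta(t_1)=O(M)$. Say that the strip of width $2^{t_1}$ to the right of $z$ contains $2^{O(M)}$ vertices. By Lemma~\ref{lemma:profile}(i),
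\[
U(t_0+\tau/4)\ge U(t_1)-0.75\tau-O(\kappa)\ge U(t_0)+\tau/20-O(\kappa).
\]
So Lemmas~\ref{lemma:dense} and~\ref{lemma:profile}(ii) yield another anchor $z'$ on $a$, at horizontal distance $2^t$ to the right of $z$, with $t_0\le t\le t_0+\tau/4$.

The strip between $z$ and $z'$ contains $\gtrapprox2^{\Theta(t)}$ anchors. By \eqref{eq:theta} and Lemma~\ref{lemma:profile}(i),
\[
\Theta(t)-2U(t+\tau/10)\ge0.4\tau-(t-t_0)-O(\kappa)\ge0.15\tau-O(\kappa).
\]
Thus, by $(\dagger)$, the height of one of these anchors differs from that of $z$ by more than $2S2^t$. The heights of $z$ and $z'$ differ by at most $2^t$. So $\Gamma$ has steep segments of both signs between $z$ and $z'$. It follows that two used steep lines cross in a slab slightly wider than this strip, and this slab contains $2^{O(M)}$ vertices.

To make these slabs disjoint, keep only every $2^{O(M)}$-th anchor in the order of abscissae.
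\end{proof}

For each cluster given by Lemma~\ref{lemma:steep}, let $h,h'$ be the two steep lines. Put $u=h\cap h'$ and $\rho=|zu|$, and let $2^{-\sigma}$ be the angle between $h$ and $h'$. Both lines are nearly vertical, and $\sigma\ge\tau/10-1\ge\tau/20$. We can walk from $z$ to $u$ inside the assigned slab, first along $\Gamma$ and then along $h$, passing $2^{O(M)}$ vertices. So Lemma~\ref{lemma:profile}(iii) gives
\begin{equation}\label{eq:rho}
U(\log\rho)=O(M).
\end{equation}

\begin{claim}\label{claim:angle}
There is a number $\sigma_1=O(M)$ such that at least half of these clusters have $\sigma\le\sigma_1$.
\end{claim}

\begin{proof}
Suppose that half of them have $\sigma>\sigma_1$, where $\sigma_1$ is a constant multiple of $M$. The implicit constants below do not depend on this multiple. On each line $h$, let $Y$ consist of the points $u$ of those clusters. These points are distinct, as they lie in different slabs. By Lemma~\ref{lemma:real}(a), there is a cluster for which every segment $J\subset h$ through $u$ contains at most $2^{O(M)}|Y\cap J|$ vertices.

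Let $t\ge\log\rho$, and let $J$ consist of the points of $h$ within distance $2^{t+\sigma_1}$ of $u$. At least $2^{U(t+\sigma_1)-O(\kappa)}-1$ lines of $A$ cross $J$. On the other hand, the second steep line through any point of $Y\cap J$ passes within distance $2^t$ of $u$, so it crosses $a$ within distance $O(2^t)$ of $z$. Hence $|Y\cap J|\le2^{U(t)+O(\kappa)}$, and
\[
U(t+\sigma_1)-U(t)=O(M).
\]
The longest run has length $\Omega(N/\kappa)$, which is much larger than $M$. Its midpoint $t$ exceeds $\log\rho$, by \eqref{eq:runs} and \eqref{eq:rho}. For this $t$, \eqref{eq:runs} gives $0.9\sigma_1=O(M)$. This is false if the multiple is large enough.
\end{proof}

Divide the directions into $2^{O(M)}$ arcs of length at most $2^{-\sigma_1-1}$. Keep $n^22^{-O(M)}$ clusters with $\sigma\le\sigma_1$ whose lines $h'$ have their direction in one common arc. Let $H$ be the family of all lines of the arrangement with direction in this arc. For each kept cluster, every line of $H$ makes an angle $\Theta(2^{-\sigma})$ with $h$, turned the same way as $h'$.

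Let $V$ be the set of the vertices $w=a\cap h$ of the kept clusters. We have $|zw|=O(\rho)$. If several clusters give the same $w$, their anchors lie on $a$ within distance $O(\rho)$ of the anchor that has the largest $\rho$. By \eqref{eq:rho} there are $2^{O(M)}$ of them. So $|V|\ge n^22^{-O(M)}$.

On every line, apply Lemma~\ref{lemma:real}(c) with $\Lambda=K$. Take for $Y$ the points of $V$ on the line, and for $Z$ its crossings with $B$ or with $H$. Discard the exceptional points, and also the first and the last $\lfloor|V|/(10n)\rfloor$ points of $V$ on every line. Some $w\in V$ survives. Fix it, together with a cluster that gives it.

On each of the two lines $\ell\in\{a,h\}$, take the ray from $w$ that meets $h'$. Consider its initial segment of length $2^t$. Let $B_\ell(t)$, $H_\ell(t)$ and $V_\ell(t)$ be the logarithms of the numbers of crossings with $B$, of crossings with $H$, and of points of $V$ on this segment.

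By \eqref{eq:rho} and Lemma~\ref{lemma:profile}(i), we can choose $t_*$ with $U(\log\rho)+M\le U(t_*)=O(M)$. Then $2^{t_*}$ is much larger than $\rho$, so both initial segments meet $h'$ when $t\ge t_*$. For such $t$, the lines of $B$ within distance $O(\rho)$ of $z$ are negligible in number, and Lemma~\ref{lemma:profile}(ii) gives
\begin{equation}\label{eq:B}
B_\ell(t)=U(t)+O(\kappa).
\end{equation}
Moreover $V_\ell(t_*)=O(M)$, since the points of $V$ on $a$ are vertices and those on $h$ are crossings with $A$. By the choice of $w$, we have $V_\ell(\infty)\ge N-O(M)$.

Let $\psi$ be $B_\ell-V_\ell$ or $H_\ell-V_\ell$. Then $\psi(t_*)\ge-O(M)$ and $\psi(\infty)\le O(M)$. By Lemma~\ref{lemma:real}(c), $\psi(t)\le\psi(t')+\kappa$ for $t_*\le t\le t'$. So $\psi$ is within $\kappa$ of the nondecreasing function $\sup_{t_*\le s\le t}\psi(s)$, whose total increase is $O(M)$. Subtracting the two choices of $\psi$ and using \eqref{eq:B}, we obtain
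\[
H_\ell(t)=U(t)+\chi_\ell(t)+O(\kappa)\qquad(t\ge t_*),
\]
where $\chi_a$ and $\chi_h$ have total variation $O(M)$.

A line of $H$ meets the chosen ray of $a$ if and only if it meets the chosen ray of $h$. The second crossing is then $\Theta(2^\sigma)$ times as far from $w$ as the first. Hence $H_a(t-c_0)\le H_h(t+\sigma)\le H_a(t+c_0)$ for an absolute constant $c_0$. For $t\ge t_*+c_0$, the function $\phi(t)=U(t+\sigma)-U(t)$ therefore satisfies
\[
\chi_a(t-c_0)-\chi_h(t+\sigma)-O(\kappa)\le\phi(t)\le\chi_a(t+c_0)-\chi_h(t+\sigma)+O(\kappa).
\]

Since $\tau/20\le\sigma=O(M)$, Lemma~\ref{lemma:choice} applies to this $\sigma$. Its numbers $s_i,s_i'$ are more than $2c_0$ apart. So the terms of \eqref{eq:large} with $s_i\ge t_*+c_0$ add up to at most the total variations of $\chi_a$ and $\chi_h$ plus $O(\kappa^2)$, which is $O(M)$. The other terms add up to at most $U(t_*+c_0+\sigma)=O(M)$, because the intervals $[s_i,s_i+\sigma]$ are disjoint.

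We conclude that $\beta M/50=O(M)$, with a constant independent of $\beta$. For large $\beta$ this is a contradiction, and Theorem~\ref{theorem:lines} is proved.\qed

\section{Proof of Theorem \ref{theorem:pseudo}}\label{section:pseudo}

The upper bound is trivial, as there are at most $\binom n2$ vertices. For the construction we rotate the picture by $45$ degrees. A \emph{wire} is a horizontal line, a vertical line, or a curve that is strictly increasing in both coordinates and unbounded in both directions. Paths follow wires upward and to the right. We build a family of wires in which any two meet at most once, and cross if they meet. In the end we rotate back and supply the missing crossings far to the right, by repeatedly exchanging neighbouring curves that have not yet crossed.

We maintain $m^2$ marked crossings. A family has \emph{size} $p\times q$ if the following conditions hold.
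\begin{enumerate}
\item The lines $x=0,\dots,p$ and $y=0,\dots,q$ are wires.
\item The marked crossings lie in the interiors of the unit cells of $[0,p]\times[0,q]$.
\item Each cell has a path from its lower left to its upper right corner that turns at all marked crossings in the cell.
\end{enumerate}
We start with size $m\times m$. The wires are the horizontal and vertical lines at the integers and half-integers in $[0,m]$, and the centers of the cells are marked.

Given a family of size $p\times q$, choose an increasing homeomorphism $\varphi$ of $\mathbb R$ with $|\varphi(t)-\lfloor t\rfloor|<1/10$ for every coordinate $t$ of a marked crossing. Apply the homeomorphism
\[
(x,y)\longmapsto\bigl(4\varphi(x)+\varphi(y)+\tfrac12,\;y\bigr).
\]
Horizontal wires stay horizontal, and all other wires become strictly increasing. The marked crossings of the cell with lower left corner $(i,j)$ move into the interior of the cell with lower left corner $(4i+j,j)$.

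Put $q^*=\lceil q/4\rceil$. Add the vertical lines $x=0,\dots,4(p+q^*)$ and those of the lines $y=0,\dots,4q^*$ that are not yet wires. Each new wire meets every other wire at most once, and crosses it if they meet.

The marked crossings in a new cell come from a single old cell, so one path turns at all of them. By monotonicity, this path stays in the new cell between the first and the last of them. Extend this piece along its first and last wires to the boundary of the cell, and then along the boundary to the two corners. In a cell without marked crossings, simply follow the boundary.

Now group the cells into $4\times4$ blocks. Since $4i+j\equiv j\pmod4$, all marked crossings of a block lie in its four diagonal cells. The paths of these cells join, corner to corner, into one path through the block. Scale by $1/4$ and exchange the axes. We obtain a family of size $p'\times q'$ with $p'=q^*$ and $q'=p+q^*$, and we have added $O(p+q)$ wires. Moreover,
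\[
3p'+2q'=2p+5q^*\le\tfrac23(3p+2q)+4 .
\]
So $3p+2q$ shrinks by a factor of at most $5/6$ in each step, as long as it is at least $24$. When it drops below $24$, we have used $O(m)$ wires in total and fewer than $24$ cells are left. The path of one of them turns at least $m^2/24$ times. Taking $m$ proportional to $n$ completes the proof.\qed

\end{document}
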